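\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Knotted components that survive every link concordance}
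\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any $n\ge2$ nontrivial knots, even of Alexander polynomial one, are the components of a link whose proper sublinks are split and which is not topologically concordant to a link with an unknotted component. We also give a link in a homology sphere that is not topologically concordant to a link in $S^3$, although each of its components is concordant to the unknot. The obstruction comes from $\SU$ representations.
\end{abstract}

\maketitle

\section{Introduction}

Extending work of Cochran \cite{Co}, Cochran--Orr \cite{CO} and Cha--Ruberman \cite{CR}, Davis and Park \cite{DP} established the following.

\begin{theorem*}
For every $n\ge2$, some $n$-component link has slice components and is not topologically concordant to a link with an unknotted component.
\end{theorem*}

The examples in \cite{Co,CO,CR} have one component that cannot be unknotted. Those in \cite{DP} have $n$ such components, all copies of $9_{46}$, and for $n\ge3$ their $2$-component sublinks are slice. Davis, Harvey and Park \cite{DHP} later developed the obstruction in terms of the Blanchfield form.

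Each of these arguments, including the smooth one in \cite{CR}, needs the component in question to have nontrivial Alexander polynomial. A knot with Alexander polynomial one bounds a locally flat disk whose complement has cyclic fundamental group \cite{FQ}, so one might expect that such a component can always be unknotted. We show that this is false, and that no hypothesis on the knots is needed.

\begin{theorem}\label{thm:two}
Any two nontrivial knots are the components of a link that is not topologically concordant to a link with an unknotted component.
\end{theorem}

For instance, both components may be the Kinoshita--Terasaka knot, which is ribbon and has Alexander polynomial one. With more components, the proper sublinks can be made as simple as their components allow.

\begin{theorem}\label{thm:main}
Let $K_1,\dots,K_n$ be any knots, where $n\ge2$. There is a link $L=L_1\cup\dots\cup L_n$, with $L_i$ isotopic to $K_i$, that satisfies the following:
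\begin{enumerate}
\item Every proper sublink of $L$ is the split union of its components.
\item If $L'$ is topologically concordant to $L$, then $L_i'$ is knotted whenever $K_i$ is.
\end{enumerate}
\end{theorem}

In particular, if the $K_i$ are nontrivial slice knots, then every proper sublink is slice and no component can be unknotted.

Davis and Park were motivated by a further question: can a link in a homology sphere fail to be concordant to a link in $S^3$ when each component is concordant to a knot in $S^3$? Smoothly, even a knot can fail to be concordant to a knot in $S^3$ \cite{Le}. Topologically, Davis \cite[Conjecture 1.1]{Da} conjectured that every link in a homology sphere is concordant to a link in $S^3$, and proved this modulo each term of the Whitney tower filtration. The next theorem answers the question and disproves the conjecture.

\begin{theorem}\label{thm:hs}
There is a $2$-component link in an integral homology sphere that satisfies the following:
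\begin{enumerate}
\item Each component is smoothly concordant, in a homology cobordism, to the unknot in $S^3$.
\item The link is not topologically concordant, in any homology cobordism, to a link in $S^3$.
\end{enumerate}
It consists of the two cores of a surgery on the Whitehead link.
\end{theorem}

The obstruction is as follows. Representations near the trivial one extend uniquely over a link concordance. Uniqueness forces a field extension to have odd degree, and this carries the extension property across an entire irreducible component of the representation variety. We explain this in Section~\ref{sect:tool}. In Section~\ref{sect:twist} we build links for which that component reaches prescribed representations of the $K_i$. Section~\ref{sect:proof} contains the proofs of the three theorems.

Several ideas have precedents. Degree arguments for extending compact representations go back to Gerstenhaber--Rothaus \cite{GR}, and were applied to ribbon concordance by Gordon \cite{Gor} and Agol \cite{Ag}. Our twisting is a form of Goldman's flows \cite{Gol}, and following a path by many small twists is in the spirit of Zentner \cite{Ze}. The two deep inputs are theorems of Kronheimer--Mrowka \cite{KM} and Fuchs--Mantova--Zannier \cite{FMZ}.

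The links of Theorem~\ref{thm:main} are not explicit, and we do not control the genus or the Alexander polynomial of $L_i'$; for the latter see \cite[Theorem 1.4]{DP}. We do not settle the case of knots in Davis's conjecture.

\section{Obstruction: Arcs of representations}\label{sect:tool}

Concordances are locally flat unless we say otherwise. Write $\pi_L$ for the group of a link $L$. Let $G$ be the algebraic group of unit quaternions, so that $G(\R)=\SU$ and $G(\C)=\SL(\C)$. Its Lie algebra $\g$ carries the usual inner product. Put $R(L)=\Hom(\pi_L,G)$.

Let $\cP$ be the real closed field of real Puiseux series in $s$. The coordinates of an element of $G(\cP)$ have squares summing to one, so they can be evaluated at $s=0$. A representation in $G(\cP)$ is \emph{infinitesimal} if it is trivial at $s=0$.

\begin{lemma}\label{lem:stallings}
Let $\Gamma$ be the group of the exterior of a concordance from $L$, in a homology cobordism between homology spheres. Every infinitesimal representation of $\pi_L$ extends uniquely to an infinitesimal representation of $\Gamma$.
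\end{lemma}

\begin{proof}
The map $\pi_L\to\Gamma$ is an isomorphism on $H_1$ and onto on $H_2$. By Stallings \cite{St} it is an isomorphism on all lower central quotients. An infinitesimal representation of a finitely generated group lies in the kernel of $G(\R[[s^{1/q}]])\to G(\R)$ for some $q$, and this kernel is an inverse limit of nilpotent groups.
\end{proof}

An \emph{arc} of an $n$-component link $L\subset S^3$ is a representation $c$ of $\pi_L$ in $G$, over the ring of convergent real power series in $s$, such that:
\begin{enumerate}
\item[(A1)] all Taylor coefficients lie in one real number field;
\item[(A2)] no meridian maps to $\pm1$, and the meridians of some component map to $1$ at $s=0$;
\item[(A3)] the image is Zariski dense in $G$.
\end{enumerate}
Its \emph{endpoint} $c(0)$ is a representation of a proper sublink. We regard $c$ either as a point of $R(L)$ over Laurent series or as a holomorphic curve defined for small $s\ne0$. A meridian that tends to $1$ has infinite order, and $G$ has no Borel subgroup over $\R((s))$. So (A3) says that this meridian fails to commute with one of its conjugates, a condition that survives perturbations of high order in $s$.

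An arc is \emph{regular} if every first-order deformation preserving the traces of the meridians is a conjugation. The tangent space of $R(L)$ then has dimension at most $n+3$. Thurston's inequality \cite[Proposition 3.2.1]{CS} says that $R(L)$ has dimension at least $n+3$ at an irreducible representation that is noncentral on each boundary torus. Hence a regular arc is a smooth point of $R(L)$, and lies on a unique irreducible component.

\begin{proposition}\label{prop:extend}
Let $c_0$ and $c_1$ be regular arcs on the same irreducible component $V$ of $R(L)$, with $c_0(0)$ trivial. Let $\Gamma$ be the group of the exterior of a concordance from $L$ in $S^3\times[0,1]$. Then $c_1(0)$ extends to a homomorphism $\Gamma\to\SU$.
\end{proposition}

\begin{proof}
Since it contains a real smooth point, $V$ is defined over $\R$. Let $E$ be its real function field and $\sigma\colon\pi_L\to G(E)$ the tautological representation. Take local coordinates on $V$ at $c_i$, and perturb them by formal series of high order so that they become algebraically independent over $\R$. This gives an embedding $\iota_i\colon E\to\cP$ such that $\iota_i\sigma$ equals $c_i(0)$ at $s=0$.

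Let $Z$ be the variety over $E$ of extensions of $\sigma$ to $\Gamma$. The meridians normally generate $\Gamma$, so any extension of $\iota_0\sigma$ to $G(\cP)$ is infinitesimal. By Lemma~\ref{lem:stallings}, $Z$ has exactly one $\cP$-point over $\iota_0$. By Tarski's transfer principle this point is defined over the real closure of $\iota_0(E)$. Its coordinates therefore generate a finite extension $\widetilde E$ of $E$.

Distinct embeddings $\widetilde E\to\cP$ extending $\iota_0$ give distinct points of $Z$, so there is only one. Thus $[\widetilde E:E]$ is odd. A polynomial of odd degree has a root in $\cP$, so $\iota_1$ also extends to $\widetilde E$. We obtain an extension $\Gamma\to G(\cP)$ of $\iota_1\sigma$, and set $s=0$.
\end{proof}

\begin{corollary}\label{cor:tool}
Suppose in addition that $c_1(0)$ kills the meridians of all components other than $L_i$, and does not kill the longitude of $L_i$. Then $L_i'$ is knotted for every $L'$ concordant to $L$.
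\end{corollary}

\begin{proof}
Restrict the extension to $\pi_{L'}$. The result factors through the group of $L_i'$ and is nontrivial on its longitude.
\end{proof}

\begin{remark}
Write such an $L$ as the closure of a string link, and let $S'$ be a string link with the same Milnor invariants of all lengths. Repeat the proof with $Z$ the variety of representations of the group of $S'$ that agree with $\sigma$ on the meridians. Again there is one $\cP$-point over $\iota_0$, and it agrees with $\sigma$ on the longitudes. This is an identity over $\widetilde E$, so it persists over $\iota_1$. Hence the $i$th component of $S'$ is knotted. Our examples thus answer \cite[Question 1.2]{DHP} in the negative, even for components of Alexander polynomial one. Without that last clause, a negative answer also follows from \cite[Theorem 1.3]{DHP} and \cite[Theorem F(i)]{Pro}.
\end{remark}

\section{Construction: Twisting}\label{sect:twist}

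In this section $L$ has $n\ge2$ components and is the closure of a braid $\beta$ on $m\ge3$ strands. Color each strand by its component. Artin's formulas make $\beta$ act on tuples $x=(x_1,\dots,x_m)\in G^m$. The action preserves the product $x_1\cdots x_m$, permutes the conjugacy classes of the entries of each color, and has fixed locus $R(L)$.

Let $F$ be the free group on $x_1,\dots,x_m$, and let $N(j)$ be the normal closure of the generators of color $j$. Put
\[
N=[\cdots[[N(1),N(2)],N(3)],\dots,N(n)]\subset\textstyle\bigcap_jN(j),
\]
with lower central series $N=N_1\supset N_2\supset\cdots$. A Zariski dense tuple with noncentral entries maps each $N_h$ to a Zariski dense subgroup. An arc is $1$ modulo $s^h$ on $N_h$. A group is not a finite union of subgroups of infinite index, so given finitely many arcs, some element of $N_h$ is nontrivial on all of them.

\subsection{The twisting operation}

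Add one more strand, with meridian $y$, and push it around the other strands along $w\in F$. The resulting pure braid $\varphi_w$ acts on pairs $(x,y)$, with $\varphi_{ww'}=\varphi_w\varphi_{w'}$. For $w=x_j$ it fixes $x_i$ when $i<j$, and
\begin{equation}\label{eq:push}
x_j\mapsto(x_jy)x_j(x_jy)^{-1},\qquad x_i\mapsto[x_j,y]x_i[x_j,y]^{-1}\ \ (i>j),\qquad y\mapsto x_jyx_j^{-1}.
\end{equation}
In general $\varphi_w(x,y)=(x',\ell_wy\ell_w^{-1})$, where $\ell_w(x,y)$ is a word of exponent sum zero in $y$. If $y=1$, then $x'=x$ and $\ell_w=w(x)$. If $w\in N$ and all entries of some color are $1$, then $x'=x$ and $\ell_w=1$.

Given $w_1,\dots,w_r\in N$, insert the braids $\varphi_{w_j}$ after $\beta$ in disjoint slabs, and close up each extra strand within its slab. The extra strands form an unlink $\gamma=\gamma_1\cup\dots\cup\gamma_r$. A point of $R(L\cup\gamma)$ is a solution $(x,y_1,\dots,y_r)$ of
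\[
x^0=\beta x,\qquad\varphi_{w_j}(x^{j-1},y_j)=(x^j,y_j),\qquad x^r=x.
\]
The preferred longitude of $\gamma_j$ is $\ell_j=\ell_{w_j}(x^{j-1},y_j)$. For $k\in\Z^r$, the Dehn filling that imposes $y_j=\ell_j^{k_j}$ turns $L$ into a link $L(k)$ in $S^3$. Erasing any color makes each $\varphi_{w_j}$ a trivial braid. Hence \emph{$L(k)$ has the same proper sublinks as $L$}.

Now let $x$ be a Zariski dense tuple whose entries have traces different from $\pm2$. Let $T$ be the space of tangent vectors to $G^m$ at $x$ that preserve these traces. Let $T^0\subset T$ consist of those that also preserve the product, and let $O\subset T$ be the tangent space to the conjugation orbit. These have dimensions $2m$, $2m-3$ and $3$. For a tangent vector $z$ put $D_wz=w^{-1}dw(z)\in\g$, and for $V\in\g$ let $D_w^*V$ be the covector $\langle D_w(\cdot),V\rangle$. The following is a version of Goldman's formula \cite{Gol}.

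\begin{lemma}\label{lem:linear}
There is a linear map $B$ from the cotangent space of $G^m$ onto $T$, polynomial in $x$, with the following properties:
\begin{enumerate}
\item For every $w$, the derivative of $x'$ with respect to $y$ at $y=1$ is $BD_w^*$.
\item The kernel of $B$ is the annihilator of $T$, and $B$ maps the annihilator of $O$ onto $T^0$.
\item If $\beta x=x$, then $d\beta$ preserves the bilinear form on $T$ given by $\omega(z,B\alpha)=\alpha(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative in (1) and the map $D_w^*$ both obey the rule $b_{ww'}=b_w\Ad(w')+b_{w'}$. So (1) holds once we use it to define $B$ on the covectors $D_{x_j}^*V$. By \eqref{eq:push}, the vector $BD_{x_j}^*V$ conjugates $x_j$ by $\Ad(x_j)V$, conjugates each later entry by $(\Ad x_j-1)V$, and fixes the earlier ones. This triangular form shows that $B$ maps onto $T$. It also shows that the kernel is spanned by the $D_{x_j}^*V$ with $V$ commuting with $x_j$, which is the annihilator of $T$.

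Since $\varphi_w$ preserves $x_1\cdots x_my$, the vector $B\sum D_{x_j}^*V_j$ changes the product by $\sum(1-\Ad x_j)V_j$. This vanishes exactly when the covector annihilates $O$, proving (2). Finally, $\beta\varphi_w\beta^{-1}=\varphi_{w'}$ for a word $w'$ with $w'(\beta x)=w(x)$. Differentiating gives $d\beta\,B\,d\beta^*=B$, which is (3).
\end{proof}

Fix an arc $c$ of $L$, and let $\K$ be the field of convergent Laurent series over its number field. Use coordinates $\xi$ on $G^m$ given by $x_j=c(x_j)\exp\xi_j$. Write $\nu$ for the order of vanishing in $s$; for a vector, take the minimum over its entries.

For $w\in N$ we have $\ell_w=1$, for all $y$, at $(s,\xi)=0$. So the equation $y=\exp(t\log\ell_w(x,y))$ has a unique solution $y$ near $1$. It is a convergent power series in $(s,\xi)$ whose coefficients are polynomials in $t$. Substituting it into $\varphi_w$ gives a map $x\mapsto x'$ that preserves the traces and the product. Let $\Psi$ be the composite of these maps for $(w_1,k_1),\dots,(w_r,k_r)$. Fixed points of $\Psi\beta$ are representations of $L(k)$.

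\begin{lemma}\label{lem:hensel}
Let $T^1$ be a complement to $O$ in $T$ at $c$. There is a constant $C$, independent of the $w_j$ and $k_j$, with the following property. Suppose that
\[
\Psi(c)=c+O(s^a),\qquad d(\Psi\beta)-1=\Theta+O(s^{e+C})\ \text{ on }T^1,
\]
where $e\ge0$, $a>2e+2C$, and $\Theta\colon T^1\to T^0$ satisfies $\nu(\Theta z)\le\nu(z)+e$. Then $L(k)$ has a regular arc with the same endpoint and the same number field as $c$.

If the hypotheses hold with $k$ replaced by a variable $t\in\C^r$ and with $\Theta,a,e$ fixed, then these arcs belong to a family $c^t$ with $c^0=c$. This family is holomorphic near $\{s=0\}\times\C^r$, and its Taylor coefficients in $s$ are polynomials in $t$.
\end{lemma}

\begin{proof}
Choose a power series $x(\zeta)$ in $2m-3$ variables, with entries conjugate to those of $c$, such that $x(0)=c$ and the derivative at $0$ has image $T^1$. Choose $2m-3$ linear functions $\epsilon$ of $\xi$, without poles in $s$, that are independent on $T^0$. The traces, the product and $\epsilon$ are local coordinates on $G^m$ over $\K$, so they are injective on an $s$-adic ball about $c$. Within this ball, $x(\zeta)$ is fixed exactly when
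\[
f(\zeta)=\epsilon(\Psi\beta x(\zeta))-\epsilon(x(\zeta))
\]
vanishes.

Put $J=df(0)$. If $C$ is large, then $J^{-1}=O(s^{-b})$ with $b=e+C_0$, where $C_0$ depends only on our choices. Substitute $\zeta=s^b\zeta'$. The equation $s^{-b}J^{-1}f=0$ becomes
\[
\zeta'+O(s^{a-2b})+(\text{terms of degree at least two in }\zeta')=0,
\]
with no poles in $s$. The implicit function theorem gives a solution $\zeta=O(s^{a-b})$, with the stated dependence on $t$. For large $C$ it lies in the ball and satisfies (A3). At the solution $df$ is still invertible and the slice $x(\zeta)$ is still complementary to $O$. Hence the new arc is regular.
\end{proof}

\subsection{Creating regular arcs}

\begin{proposition}\label{prop:regular}
Let $K_1,\dots,K_n$ be knots, $n\ge2$. For each nontrivial $K_i$, fix a nonabelian $\SU$ representation $\rho_i$ with algebraic coordinates. There is a link with the same proper sublinks as the split union $K_1\sqcup\dots\sqcup K_n$ that has regular arcs whose endpoints are the trivial representation and each of the $\rho_i$.
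\end{proposition}

\begin{proof}
Let $L$ be the split union. Choose general vectors $X_j\in\g(\Q)$. Let $c_0$ be abelian on the group of each $K_j$, sending its meridian to $(1+sX_j)(1-sX_j)^{-1}$. Define $c_i$ in the same way, but use $\rho_i$ on the group of $K_i$. These are arcs, and their coordinates are rational functions of $s$. We will twist along words that are very close to $1$ on these arcs but have comparatively large derivatives.

\emph{Step 1.} An element $A\in\Q[F]$ gives a function $A(x)\in\End\g$ through the adjoint representation. Let $I_i$ be the ideal of those $A$ with $A(c_i)=0$, and let $I$ be the intersection of the $I_i$. We claim that for each $z\in T\setminus O$ at $c_i$, some $A\in I$ has $dA(z)\ne0$.

Suppose first that $dA(z)=0$ for all $A\in I_i$. Then $z$ defines a derivation $\partial$ from $\A=\Q[F]/I_i$ to $\End\g_\K$. By (A3), $\A$ spans $\End\g_\K$, so it is a prime ring satisfying a polynomial identity. By Posner's theorem in the form of \cite{Ro}, inverting its nonzero central elements gives a central simple algebra over a field $\mathcal Z$. This field consists of rational functions of $s$, so it has transcendence degree at most one over $\Q$. Extend $\partial$ by the quotient rule.

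Let $\mu$ be a meridian with nonconstant trace, and put $P=\mu+\mu^{-1}-2$. For every tuple $x$ we have $P(x)^2=\tau(x)P(x)$, where $\tau=(\tr\mu)^2-4$. Thus $\tau(c_i)\in\mathcal Z$, and it is transcendental. As $z$ preserves $\tr\mu$, differentiating the identity gives $\partial\tau=0$. So $\partial$ vanishes on $\mathcal Z$ and is therefore inner, say $\partial=[E,\cdot]$. For $g\in F$ the operator $(\partial g)g^{-1}=E-gEg^{-1}$ is skew, so we may replace $E$ by its skew part. This says that $z\in O$, a contradiction.

Next, $I_j\not\subset I_i$ for $j\ne i$. If $i\ne0$, use $g-1$, where $g$ is a commutator of words of color $i$ with $\Ad\rho_i(g)\ne1$. If $i=0$, use a rational polynomial in a meridian of $K_j$ that vanishes under $\Ad\rho_j$. Since $c_i(F)$ spans $\End\g_\K$, we can now multiply $A$ on the left by an element of $\prod_{j\ne i}I_j$ while keeping $dA(z)\ne0$. This proves the claim.

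Choose finitely many $A\in I\cap\Z[F]$ whose derivatives are jointly injective on $T^1$ at every $c_i$. Multiply them on the right by finitely many words that span $\End\g_\K$ at every $c_i$. The resulting finite set satisfies
\begin{equation}\label{eq:detect}
\min_A\nu\big(dA(z)Y\big)\le\nu(z)+\nu(Y)+C\qquad(z\in T^1,\ Y\in\g_\K).
\end{equation}
Here and below, $C$ denotes constants depending only on the choices made so far.

\emph{Step 2.} Take $h$ very large and $g\in N_h$ nontrivial on every $c_i$. Write $A=\sum a_lg_l$ with $a_l\in\Z$ and $g_l\in F$. Every element of the rational Malcev completion of a free nilpotent group has a power in the group itself. Applying this in class four gives an integer $q_A>0$ and a word $w_A\in N$ in the elements $g_lgg_l^{-1}$ such that
\[
\log w_A=q_A\,A\log g+\big(\text{brackets of length at least five in the }\Ad(g_l)\log g\big).
\]
Twist along all the $w_A$, with every $k_j=1$.

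Fix $c=c_i$, and put $Y=\log c(g)$ and $\delta=\nu(Y)\ge h$. Since $A(c)=0$,
\[
w_A(c)=1+O(s^{5\delta}),\qquad D_{w_A}=M_A+O(s^{4\delta}),\qquad\text{where }M_Az=q_A\,dA(z)Y.
\]
The map $M_A$ is $O(s^\delta)$ and vanishes on $O$. The derivative $\Lambda_A$ of $\ell_{w_A}$ with respect to $y$ at $(c,1)$ is $O(s)$. Solving $y=\ell_{w_A}(x,y)$ and using Lemma~\ref{lem:linear} gives
\[
\Psi(c)=c+O(s^{5\delta}),\qquad d\Psi=1+\Pi+O(s^{4\delta}),\qquad\Pi=\sum_ABM_A^*(1-\Lambda_A)^{-1}M_A.
\]
Put $\Theta=d\beta-1+\Pi\,d\beta$. It maps $T^1$ to $T^0$.

\emph{Step 3.} Let $z\in T^1$ have $\nu(z)=0$. We show that $\nu(\Theta z)\le2\delta+C$, and may assume $\nu(\Theta z)\ge2\delta$. Then $(d\beta-1)z=O(s^{2\delta})$, so $z=z_0+O(s^{2\delta-C})$ with $z_0\in T^1$ fixed by $d\beta$. By Lemma~\ref{lem:linear}(3), $\omega(z_0,(d\beta-1)z)=0$. Hence
\[
\omega(z_0,\Theta z)=\sum_A\big\langle M_Az_0,(1-\Lambda_A)^{-1}M_Az_0\big\rangle+O(s^{4\delta-C}).
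\]
The leading terms in the sum are real sums of squares, so they do not cancel. Its order is therefore $2\min_A\nu(M_Az_0)$, which is at most $2\delta+C$ by \eqref{eq:detect}. For large $h$ this proves the estimate. Lemma~\ref{lem:hensel} now applies at every $c_i$, with $a=5\delta$ and $e=2\delta+C$.
\end{proof}

\subsection{Joining the arcs}

\begin{proposition}\label{prop:join}
Suppose that $L$ has regular arcs $c_0,\dots,c_p$. Then some link with the same proper sublinks has regular arcs with the same endpoints, all on one irreducible component of its representation variety.
\end{proposition}

We will first join the arcs in $R(L\cup\gamma)$, and then fill the components of $\gamma$ one at a time.

If all $w_j$ lie in $N_h$, then $\Psi$ is the identity modulo $(s,\xi)^h$. By regularity, $d\beta-1$ is injective on $T^1$. Fix $h$ so large that Lemma~\ref{lem:hensel} applies at each $c_i$, with $\Theta=d\beta-1$, for every list of words in $N_h$. This gives families $c_i^t$. We use only words in
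\[
\mathcal W=\{w\in N_h: c_i(w)\ne1\text{ for all }i\}.
\]

Let $\cS$ be the complex variety of points of $R(L\cup\gamma)$ at which every $\tr\ell_j\ne\pm2$, together with a choice of eigenline for each $\ell_j$. Let $u_j$ and $v_j$ be the eigenvalues of $\ell_j$ and $y_j$ on this line. The variety $\cS$ and these functions are defined over $\Q$.

Suppose $k\in\Z^r$ and every $\ell_j$ is nontrivial on $c_i^k$. Near a lift of $c_i^k$, the equations $v_j=u_j^{k_j}$ cut out $R(L(k))$, whose tangent space has dimension $n+3$. By Thurston's inequality, $\cS$ has dimension at least $n+r+3$ there. Therefore
\begin{equation}\label{eq:smooth}
\text{at each lift of $c_i^k$, $\cS$ is smooth and the $d(v_ju_j^{-k_j})$ are independent.}
\end{equation}

Let $X$ be the smooth irreducible variety of tuples in $\SL(\C)^m$ whose traces differ from $\pm2$ and depend only on the color. Let $\pi\colon X\to\C^n\times\SL(\C)$ record the traces and the product. The braid $\beta$ preserves each fiber of $\pi$. On the Zariski open set $X^\circ$ of dense tuples, $\pi$ is a submersion with vertical tangent space $T^0$.

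\begin{lemma}\label{lem:fiber}
Over a nonempty Zariski open set, $\pi$ is a fiber bundle whose fibers are connected, simply connected, and contained in $X^\circ$.
\end{lemma}

\begin{proof}
A morphism of smooth connected varieties is a fiber bundle over a nonempty Zariski open set \cite[Lemma 1.5(A)]{No}. General traces exclude finite and nonabelian dihedral images, and a general product excludes reducible ones.

A general fiber $\Phi=\{x_j\in C_j,\ x_1\cdots x_m=g\}$ is smooth of pure dimension $2m-3$. The conjugacy classes $C_j$ are affine quadrics, homotopy equivalent to $S^2$. After applying a braid, we may assume that the first two entries have different colors. Project $\Phi$ to the simply connected variety $\Sigma=C_3\times\dots\times C_m$, and put $b=g(x_3\cdots x_m)^{-1}$. The fiber is the conic
\[
\{x_1\in C_1:\tr(x_1^{-1}b)=\tr C_2\}.
\]
It is empty when $b=\pm1$, which happens in codimension at least two. It is a parabola when $b$ is parabolic. Otherwise, diagonalizing $b$ puts it in the form $\{\eta\eta'=\kappa(b)\}$. Here $\kappa(b)=0$ for finitely many values of $\tr b$, and these values are attained. Every component of $\Phi$ dominates $\Sigma$ by dimension, so $\Phi$ is irreducible.

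Over an open set $U\subset\Sigma$ the projection is a bundle with fiber $\C^*$. The group $\pi_1(U)$ is normally generated by small loops about the divisors in $\Sigma\setminus U$. The projection has local sections at general points of these divisors, so the loops have lifts that are null-homotopic in $\Phi$. Hence $\pi_1(\Phi)$ is normally generated by a loop in the fiber $\C^*$; compare \cite[Lemma 1.5(C)]{No}. That loop shrinks to the node of a fiber with $\kappa=0$.
\end{proof}

For an irreducible variety $S\subset\cS$ containing lifts $\tilde c_i$ of the arcs as smooth points, on which $v_1=\dots=v_j=1$, consider the following condition.
\begin{enumerate}
\item[$(*_j)$] If $f\in\C(S)$ has a positive power that is a monomial in $v_1,\dots,v_j$, then $f$ takes the same value on all the $\tilde c_i$.
\end{enumerate}
Such an $f$ is regular at smooth points, and its value on $\tilde c_i$ is a root of unity.

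\begin{lemma}\label{lem:connect}
There are $w_1,\dots,w_r\in\mathcal W$ and lifts of $c_0,\dots,c_p$ that lie on one irreducible component of $\cS$ and satisfy $(*_r)$.
\end{lemma}

\begin{proof}
We first show that at $x\in X^\circ$ the differentials $d\tr w$, for $w\in\mathcal W$, span $(T/O)^*$. Suppose that they all kill $z\in T$. Fix $g\in\mathcal W$. For $w\in N_h$, all but finitely many $wg^a$ lie in $\mathcal W$. The recurrence
\[
\tr wg^{a+1}+\tr wg^{a-1}=\tr g\,\tr wg^a
\]
then shows that $z$ kills $d\tr w$. So the first-order deformation $z$ does not change the character of the irreducible representation $x|_{N_h}$. After a conjugation it is trivial on $N_h$. Since $N_h$ is normal and has no invariants in $\g$, it is then trivial on $F$. Thus $z\in O$. By the Noetherian property, one finite list of words spans at every point of $X^\circ$.

For a word $w$ and small $\tau\in\C$, solve
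\[
y=\exp\big(\tau(\ell_w-\ell_w^{-1})\big)
\]
for $y$ near $1$. The solution commutes with $\ell_w$, so $\varphi_w$ gives a map $x\mapsto x'$ preserving the fibers of $\pi$. Its derivative in $\tau$ at $0$ is a fixed nonzero multiple of $B(d\tr w)$. Let $\Phi_\tau$ be the composite over our list, with one parameter for each word. By Lemma~\ref{lem:linear}(2), $\tau\mapsto\Phi_\tau(x)$ is a submersion into the fiber of $\pi$ near $\tau=0$. Restrict $\tau$ to the orthogonal complement of the kernel of its derivative at $0$. The inverse function theorem then gives a continuous function $\tau(x,x')$, defined for nearby points of the same fiber, with $\Phi_{\tau(x,x')}(x)=x'$ and $\tau(x,x)=0$.

Put $p_i=c_i(s_0)$ for a small $s_0\ne0$. Consider pairs consisting of a point $x\in X^\circ$ and a path from $\beta x$ to $x$ in its fiber in $X^\circ$. By Lemma~\ref{lem:fiber}, the pairs with $x$ in a general fiber form a path-connected space. Since $\pi$ is a submersion at $p_i$, the pair given by $p_i$ and the constant path can be moved into that space. So these constant pairs are joined to one another by paths of pairs.

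Subdivide the paths from $\beta x$ to $x$ into $Q$ steps, uniformly so short that $\tau(\cdot,\cdot)$ applies to each step. Let $w_1,\dots,w_r$ be our list repeated $Q$ times. The solutions $(x,\tau)$ of $\Phi_\tau(\beta x)=x$, with each block of parameters in the range where it is submersive, form a complex manifold. We have shown that all the $(p_i,0)$ lie in one connected component.

Remove from that component the proper analytic subset where some $\tr\ell_j=\pm2$. Then pass to a connected finite cover $\cM$ on which eigenlines are chosen. The Zariski closure of the image of $\cM$ in $\cS$ is irreducible and contains a lift of each $c_i$. By \eqref{eq:smooth} it lies in a unique component. On $\cM$ we have $v_j=\exp(\tau_j(u_j-u_j^{-1}))$. So a function $f$ as in $(*_r)$ is a constant times the exponential of a rational combination of the $\tau_j(u_j-u_j^{-1})$. It equals that constant wherever $\tau=0$.
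\end{proof}

To fill the curves we use the toric Bertini theorem \cite[Theorem 1.5]{FMZ}. Let $W$ be an irreducible variety, finite over a nonempty open subset of a complex torus $(\C^*)^l$, and suppose that its pullback by each power map is irreducible. The theorem provides a finite union of proper algebraic subgroups such that, for any subtorus $H$ not contained in this union, the preimage in $W$ of each coset of $H$ is irreducible.

\begin{lemma}\label{lem:bertini}
Let $S$ be a smooth irreducible variety and $(u,v)\colon S\to(\C^*)^2$ a dominant morphism. The following holds for all large $k$ divisible by a suitable integer. Suppose that finitely many punctured holomorphic disks in $\{v=u^k\}$ are given, that on each $u$ is nonconstant and tends to $1$, and that each root of $v$ in $\C(S)$ has the same limit on all of them. Then the disks lie in one irreducible component of $\{v=u^k\}$.
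\end{lemma}

\begin{proof}
The group $\C(S)^*/\C^*$ is free abelian, so the subgroup generated by $u$ and $v$ has finite index $e$ in its saturation. Accordingly $(u,v)$ factors through an isogeny $\mathbb T\to(\C^*)^2$ of degree $e$, such that no primitive character of $\mathbb T$ is a proper power in $\C(S)$.

Over a small enough open set $U\subset\mathbb T$, factor the map as $S\to W\to U$. Here $W\to U$ is finite and $S\to W$ is flat with irreducible fibers. By Kummer theory, the pullbacks of $W$ by power maps are irreducible. The preimage of $\{v=u^k\}$ in $\mathbb T$ is a union of cosets of a one-dimensional subtorus, and these subtori are distinct for distinct $k$. So for large $k$ each coset meets $U$, and the part of $S$ over that intersection is irreducible by the Bertini theorem. Since $u$ is nonconstant, each disk lies in the closure of one of these parts.

The cosets are distinguished by a character $\chi$ of $\mathbb T$ with $\chi^a=vu^{-k}$, where $a$ divides $e$. If $e$ divides $k$, then $\chi u^{k/a}$ is a root of $v$. Hence $\chi$ has the same value on all the disks.
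\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:join}]
Take the words of Lemma~\ref{lem:connect}. By downward induction on $j$ we choose $k=(0,\dots,0,k_{j+1},\dots,k_r)$ so that:
\begin{itemize}
\item every $\ell_l$ is nontrivial on every $c_i^k$;
\item the $c_i^k$ have lifts $\tilde c_i$ on one component $S_j$ of $\{v_l=u_l^{k_l}\text{ for }l>j\}\subset\cS$;
\item these lifts satisfy $(*_j)$.
\end{itemize}
The case $j=r$ is Lemma~\ref{lem:connect}, and the case $j=0$ proves the proposition. By \eqref{eq:smooth}, the $\tilde c_i$ are smooth points and $v_1,\dots,v_j$ are algebraically independent on $S_j$. We replace $S_j$ by its smooth locus.

We record one uniform bound. On a real arc, $(\tr\ell_l)^2-4$ is minus a sum of squares, so it has even order. The lifts are therefore power series in $s$, with coefficients in a field obtained by adjoining $r(p+1)$ square roots to a fixed number field. This field has degree bounded independently of $k$. Choose $M$ so that $\zeta^M=1$ for every root of unity $\zeta$ in a field of at most that degree.

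\emph{Step 1: a cover of $S_j$.} Let $\Lambda\subset\Q^j$ consist of those $a$ for which the fractional monomial $v^a$ has a branch in $\C(S_j)$. The group $\Lambda/\Z^j$ is finite; let $e$ be its exponent and put $D=eM$. In the tower of covers obtained by adjoining all the $v^a$, take the component containing the lift of $\tilde c_0$ on which every $v^a=1$. By Kummer theory and $(*_j)$, the lifts of any $\tilde c_i$ to this component are given by the characters of $\Q^j/\Z^j$ that are trivial on $\Lambda$. These include all $e$th powers of characters.

Let $\widetilde S$ be the intermediate cover obtained by adjoining $v_1^{1/D},\dots,v_{j-1}^{1/D}$. Use $e$th powers of characters trivial on the last coordinate. For each $i$ and each tuple $\eta=(\eta_1,\dots,\eta_{j-1})$ of $M$th roots of unity, we get a lift $\tilde c_{i,\eta}$ to $\widetilde S$ on which $v_l^{1/D}=\eta_l$. Each root of $v_j$ in $\C(\widetilde S)$ has the same value on all these lifts.

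\emph{Step 2: choosing $k_j$.} On $\tilde c_0$ the function $u_j$ is nonconstant while $v_j=1$. Since $v_j$ is not constant on $\widetilde S$, the map $(u_j,v_j)$ is dominant. Choose $k_j$ as in Lemma~\ref{lem:bertini} for $\widetilde S$. The Taylor coefficients of $c_i^t$ are polynomials in $t$, so by excluding finitely many values we keep every $\ell_l$ nontrivial on the new arcs.

Let the $j$th parameter $t$ in the family $c_i^t$ vary over a disk containing $0$ and $k_j$. Away from a proper analytic subset, and after a connected finite cover, this family lifts to $\cS$ starting from $\tilde c_i$. It is an irreducible family through a smooth point of $S_j$, so it stays in the closure of $S_j$. At $t=k_j$ it gives a lift $\tilde c_i'$ of the new arc, which lies in $S_j$ by \eqref{eq:smooth}.

Along the family, $v_l=1$ for $l<j$. So it lifts further to $\widetilde S$ with $v_l^{1/D}=\eta_l$, giving arcs $\tilde c_{i,\eta}'$ above $\tilde c_i'$. Also $v_j=u_j^t$ along the family. An $a$th root of $v_j$ is thus a constant times $\exp(t\log u_j/a)$, and its limit as $s\to0$ does not depend on $t$. By Lemma~\ref{lem:bertini}, all the $\tilde c_{i,\eta}'$ lie on one irreducible variety $\widetilde S'\subset\{v_j=u_j^{k_j}\}$. Its image lies in a component $S_{j-1}$ containing every $\tilde c_i'$.

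\emph{Step 3: condition $(*_{j-1})$.} Let $\mathcal U$ be the finite abelian group of functions occurring in $(*_{j-1})$, modulo monomials and constants. We must show that the characters $\theta_i(f)=f(\tilde c_i')/f(\tilde c_0')$ of $\mathcal U$ are trivial.

Normalize $f$ by $f(\tilde c_0')=1$. An automorphism of $\C$ fixing the coefficients of the lifts preserves $S_{j-1}$, since this is the only component through $\tilde c_0'$. It then fixes $f$. So $\theta_i(f)$ lies in the coefficient field, and $\theta_i^M=1$.

Suppose that the class of $f$ is killed by $D$. On $\widetilde S'$, the function $f$ is a constant times $\prod(v_l^{1/D})^{a_l}$. Evaluating at the $\tilde c_{i,1}'$ gives $\theta_i(f)=1$. Evaluating at the $\tilde c_{0,\eta}'$ shows that $M$ divides every $a_l$, so the class of $f$ is killed by $e$. Thus every element of $\mathcal U$ killed by $eM$ is killed by $e$. It follows that for each prime dividing $M$, the corresponding primary part of $\mathcal U$ is killed by $e$, and so $\theta_i$ is trivial on it. Together with $\theta_i^M=1$, this gives $\theta_i=1$.
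\end{proof}

\section{Proofs of Theorems~\ref{thm:two}, \ref{thm:main}, and \ref{thm:hs}}\label{sect:proof}

Theorem~\ref{thm:two} is the case $n=2$ of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $K_i$ is nontrivial, then the group of $+1$ surgery on $K_i$ has an $\SU$ representation with noncyclic image \cite[Theorem 1]{KM}. This gives a representation of the knot group that is nontrivial on the longitude, and hence nonabelian. Such representations form a semialgebraic set defined over $\Q$, so one of them, $\rho_i$, has algebraic coordinates.

Apply Proposition~\ref{prop:regular} and then Proposition~\ref{prop:join}. We obtain a link $L$ with the same proper sublinks as $K_1\sqcup\dots\sqcup K_n$, which is (1). One irreducible component of $R(L)$ contains regular arcs ending at the trivial representation and at every $\rho_i$. Corollary~\ref{cor:tool} gives (2).
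\end{proof}

The group of a concordance in a homology cobordism need not be normally generated by meridians. For the last theorem we therefore apply the parity argument to the link in $S^3$, along an explicit real curve.

\begin{proof}[Proof of Theorem~\ref{thm:hs}]
The group of the Whitehead link is
\[
\pi=\langle a,b\mid aw=wa\rangle,\qquad w=bab^{-1}a^{-1}b^{-1}ab.
\]
The longitude commuting with the meridian $a$ is $\lambda=wa^{-1}=[b,ab^{-1}a^{-1}]$. A symmetry of the link exchanges $a$ and $b$.

Choose $q=\pm2$ so that filling along $m_1=a\lambda^q$ turns the other component into the stevedore knot $6_1$. Let $m_2$ be the image of $m_1$ under the symmetry. Filling along $m_1$ and $m_2$ gives a homology sphere, and we let $L$ be the pair of cores. Each component of $L$ is the core of a $\pm1/2$ surgery on the slice knot $6_1$. Performing this surgery along a smooth concordance to the unknot proves (1).

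Let $x,y,z$ be the traces of $a,b,ab$. The identity $g+g^{-1}=\tr g$ expresses $w$ as a linear combination of $1,a,b$. In it, the coefficient of $b$ is the negative of
\begin{equation}\label{eq:cubic}
z^3-xyz^2+(x^2+y^2-2)z-xy.
\end{equation}
So an irreducible pair $(a,b)$ defines a representation of $\pi$ exactly when \eqref{eq:cubic} vanishes. For $0<t<\sqrt2$, take the solution with $x=y>0$ given by
\[
z=\frac{2+t}{1+t},\qquad x^2=4-\frac{t}{1+t}-t(1+t).
\]
Trace identities give
\[
\tr[a,b]=2-t^2,\qquad\tr\lambda=2-\frac{t^3(t+2)}{1+t}.
\]
Since $|x|<2$ and $\tr[a,b]<2$, these are irreducible $\SU$ characters. As $t$ increases, $x$ decreases from $2$ to $0$ with nonzero derivative, and $\tr\lambda$ decreases from $2$ to $-2$.

Write the eigenvalues of $a$ and $\lambda$ on a common eigenline as $e^{i\theta}$ and $e^{i\phi}$, with $\theta$ increasing from $0$ to $\pi/2$ and $\phi$ starting at $0$. For small $t$ we have $\theta\sim\sqrt{t/2}$ and $\phi=O(t^{3/2})$. Thus $\theta+q\phi$ starts out positive and tends to $\pi/2\pm2\pi$. It equals a multiple of $2\pi$ at some $x^*\in(0,2)$. There $m_1=1$, and by symmetry $m_2=1$.

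Let $P(x)$ be the list of traces of $a,b,\lambda,m_1,m_2$ along this curve. It is semialgebraic and real analytic on $(0,2)$.

Suppose that $L$ is concordant to $L'\subset S^3$ in a homology cobordism. The concordance identifies the peripheral subgroups, so each character of $\pi_{L'}$ has a corresponding list of five traces. We claim that for all $x<2$ close to $2$, exactly one $\SU$ character $\chi_x$ of $\pi_{L'}$ has list $P(x)$.

By Tarski's principle it suffices to check this over $\cP$, at $x=2-s$. A representation of $\pi_{L'}$ with this list is trivial on the meridians at $s=0$, so it is infinitesimal. Apply Lemma~\ref{lem:stallings} at both ends of the concordance. It matches the infinitesimal representations of $\pi_{L'}$ with those of $\pi$, preserving conjugacy and peripheral traces. An infinitesimal representation of $\pi$ with list $P(2-s)$ exists, by the curve above. Any such representation is irreducible because $\tr\lambda\ne2$. Its character is unique because $z=2$ is a simple root of \eqref{eq:cubic} at $x=y=2$. This proves the claim.

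For $x$ close to $2$, the $\chi_x$ lie on an irreducible real algebraic curve in the character variety of $\pi_{L'}$. The real points of its smooth projective model form a union of circles, on which $x=\tr a$ is a nonconstant rational function. Let $J$ be the component of $\{x^*<x<2\}$ that contains these $\chi_x$. It is an open interval. By analytic continuation, the list of traces is $P(x)$ throughout $J$.

The points of $J$ that give $\SU$ characters form a closed subset, by compactness. They also form an open subset. Indeed, they are irreducible, since $\lambda$ is a product of commutators and $\tr\lambda\ne2$; and a real character near an irreducible unitary one is unitary. So all of $J$ consists of $\SU$ characters.

If $x$ tended to $2$ at both ends of $J$, then by the claim both ends would parametrize the $\chi_x$. This is impossible, since the smooth model maps birationally to the curve. So $x$ tends to $x^*$ at one end. In the limit we get an $\SU$ representation of $\pi_{L'}$ that kills both meridians but not the longitude $\lambda$. The meridians of a link in $S^3$ normally generate its group, and this contradiction proves (2).
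\end{proof}

\end{document}
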